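# Bulk and edge correlations of complex symmetric and complex self-dual random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamazaki, Kawabata, Kura and Ueda found numerically that non-Hermitian random matrices show three kinds of local statistics in the bulk. They are represented by the complex Ginibre ensemble, by complex symmetric Gaussian matrices (class AI†), and by complex self-dual Gaussian matrices (class AII†). We determine the last two rigorously. All correlation functions converge, in the bulk and at the edge, to explicit finite-dimensional integrals, and the bulk point processes converge in law. The bulk pair correlation is evaluated in closed form through an exact identity with the form factor of Dyson's circular ensembles. It approaches its limit like the inverse sixth power of the distance, and in class AI† the repulsion carries a logarithm. We also find the density of class AII† for every matrix size, together with its edge profile.

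## 1. Introduction

This paper concerns the eigenvalues of Gaussian non-Hermitian matrices with a transposition symmetry. There are two cases.

- $\beta=1$ (class AI†): put $\iota=1$, $\varepsilon=1$, $\operatorname{Det}=\det$, and let $e_n$ be the $n\times n$ identity.
- $\beta=4$ (class AII†): put $\iota=2$, $\varepsilon=-1$, $\operatorname{Det}=\operatorname{Pf}$, and let $e_n$ be the direct sum of $n$ copies of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

Write $\theta=\beta/2=\iota^2/2$, $\operatorname{tr}=\iota^{-1}\operatorname{Tr}$, and $\|X\|^2=\operatorname{tr}X^*X$ for matrices of any shape. The space
$$V_n=\{X\in\mathbb C^{\iota n\times\iota n}:X^T=\varepsilon X\}$$
has complex dimension $d_n=\iota n(\iota n+\varepsilon)/2$. We normalize its Lebesgue measure so that $e^{-\|X\|^2}dX$ is a probability measure, called the standard Gaussian. This measure is invariant under the unitary congruences $X\mapsto v^TXv$.

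Let $A,B\in V_N$ be independent standard Gaussians. The *Gaussian ensemble* and the *spherical ensemble* consist of the $N$ zeros of
$$z\mapsto\operatorname{Det}(A-\sqrt\theta\,z\,e_N)\qquad\text{and}\qquad z\mapsto\operatorname{Det}(A-zB/\sqrt N),$$
respectively. The former are the distinct eigenvalues of the complex symmetric or self-dual matrix $\theta^{-1/2}e_N^{-1}A$. They fill the disc of radius $\sqrt N$ with density about $1/\pi$. We denote the $k$-point correlation functions of the two ensembles by $\rho_N^{(k)}$ and $\hat\rho_N^{(k)}$.

Without the symmetry one has the Ginibre ensemble, which is determinantal. Its limiting pair correlation and edge density are
$$\frac1{\pi^2}\left(1-e^{-|w_1-w_2|^2}\right)\qquad\text{and}\qquad\frac1{2\pi}\operatorname{erfc}(\sqrt2\,\xi).\tag{1.1}$$
Hamazaki, Kawabata, Kura and Ueda [2] conjectured, from simulations and small matrices, that AI† and AII† have bulk statistics different from (1.1) and from each other, and that these three kinds are universal. The self-dual ensemble had been studied earlier by Hastings [3], and the three edges are compared in [4]. No determinantal or Pfaffian structure is known for the two symmetric ensembles, and it has been an open problem to determine their local correlations.

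Averages of characteristic polynomials were obtained from dualities and sigma models in [5–8]. Akemann, Fyodorov and Savin [9] found the one-point density of class AI†, including its edge profile. Crumpton and Mezzadri [10] studied the density in the crossover to the Ginibre ensemble. Chen, Xiao and Ryu [11] treat eigenvector statistics by the non-rigorous replica method. As we recall it, 2026 preprints of the same group, which we have not been able to consult, also express the joint densities through Calogero scattering states and predict the bulk pair correlations by replica continuation from Hermitian ensembles. For the formulas of Theorem 1.2 we therefore claim only the proof. We know of no earlier limit theorem for $k\ge2$ in either class.

Our first result covers every $k$.

**Theorem 1.1.** *Let $\beta\in\{1,4\}$ and $k\ge1$, and define $R_k^{\rm bulk}$ and $R_k^{\rm edge}$ by (2.8). The following limits hold in $L^1_{\rm loc}(\mathbb C^k)$ as $N\to\infty$.*

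*(i) For each $|z|<1$,*
$$\rho_N^{(k)}(\sqrt Nz+w_1,\dots,\sqrt Nz+w_k)\to R_k^{\rm bulk}(w),\qquad\text{and}\qquad\hat\rho_N^{(k)}(w)\to R_k^{\rm bulk}(w).$$

*(ii) For each $|z|=1$,*
$$\rho_N^{(k)}\big((\sqrt N+w_1)z,\dots,(\sqrt N+w_k)z\big)\to R_k^{\rm edge}(w).$$

*There is a unique point process with correlation functions $(R_k^{\rm bulk})_{k\ge1}$, and the processes in (i) converge to it in law.*

For $k=2$ the bulk limit can be evaluated.

**Theorem 1.2.** *We have $R_1^{\rm bulk}=1/\pi$ and $R_2^{\rm bulk}(w_1,w_2)=\pi^{-2}g_\beta(|w_1-w_2|^2)$, where*
$$g_1(y)=1-\int_0^1\frac{4\tau^2(1+\tau)}{(1+2\tau)^2}e^{-\tau y}\,d\tau-\int_1^\infty\frac{8\tau^2}{(4\tau^2-1)^2}e^{-\tau y}\,d\tau,$$
$$g_4(y)=1+\frac{e^{-y}}2\left[(y-1)\int_0^y\frac{\sinh s}s\,ds-\frac{y-1}{y}\cosh y-\frac{y+1}{y^2}\sinh y\right].$$
*In particular,*
$$g_1(r^2)\sim r^2\log\frac1r,\qquad g_4(r^2)\sim\frac23r^2\qquad(r\to0),$$
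$$g_1(r^2)-1\sim-\frac8{r^6},\qquad g_4(r^2)-1\sim\frac1{r^6}\qquad(r\to\infty).$$

Comparison with (1.1) shows that the three bulk processes are pairwise different, as predicted in [2].

Theorem 1.2 comes from an identity at finite $N$. Let the angles $\varphi_1,\dots,\varphi_N$ have density proportional to $\prod_{j<l}|e^{i\varphi_j}-e^{i\varphi_l}|^\beta$. Define the form factor $\kappa_N(n)=\mathbb E|\sum_je^{in\varphi_j}|^2$ for $n\ge1$, and set $\kappa_N(0)=0$.

**Theorem 1.3.** *For every $N$ we have $\hat\rho_N^{(1)}(z)=\pi^{-1}(1+|z|^2/N)^{-2}$, and for $z\ne w$,*
$$\frac{\hat\rho^{(2)}_N(z,w)}{\hat\rho_N^{(1)}(z)\hat\rho_N^{(1)}(w)}=1+\frac1{N^2}\sum_{n\ge1}n^2\big(\kappa_N(n+1)-2\kappa_N(n)+\kappa_N(n-1)\big)t^{n-1},$$
*where $t=|N+z\bar w|^2/\big((N+|z|^2)(N+|w|^2)\big)$.*

The last result is the self-dual counterpart of the density in [9]. Let $\mathcal Q(x)=e^{-x}\sum_{j<2N}x^j/j!$.

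**Theorem 1.4** ($\beta=4$)**.** *With $x=2|z|^2>0$,*
$$\pi\rho_N^{(1)}(z)=\frac12\mathcal Q(x)+\frac{2N+1-x}4\int_x^\infty\Big(\frac xy\Big)^{N-\frac12}e^{(y-x)/2}\mathcal Q(y)\frac{dy}y.\tag{1.2}$$
*For $\xi\in\mathbb R$,*
$$\lim_{N\to\infty}\pi\rho_N^{(1)}(\sqrt N+\xi)=\frac14\operatorname{erfc}(2\xi)-\xi e^{-2\xi^2}\int_\xi^\infty e^{2s^2}\operatorname{erfc}(2s)\,ds.\tag{1.3}$$

Thus the density on the edge is a quarter of its bulk value, whereas in (1.1) it is a half. We do not prove universality for non-Gaussian entries, and at the edge we prove only the convergence of correlation functions.

The method has parallels with Molag's treatment of determinantal processes on $\mathbb C^d$ [1]. There a Hermite expansion in many variables is graded by total degree and summed with Mehler's formula. What remains is an integral of fixed dimension with the large parameter in the exponent, and the edge is the place where its saddle point reaches a singularity.

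Both halves of this idea have analogues here. Mehler's formula on $V_N\cong\mathbb C^{d_N}$, graded by total degree, gives Theorem 1.3. For Theorem 1.1 we find an integral of fixed dimension whose saddle manifold collapses at the edge. The saddle and pole analysis of [1] applies directly in Theorem 1.4. The combination of a reduction to invariant subspaces with a duality follows the strategy of Maltsev and Osman [12] for matrices without symmetry. Hermite expansions of $\log|f|$ are a standard tool for zeros of Gaussian analytic functions [13].

Section 2 derives the integral representation, and Section 3 analyses it. Section 4 contains the computations at finite $N$. The theorems are proved in Section 5.

## 2. Approach and set up

We use the following standard fact [14, 15]. The $n$ distinct squared singular values of a standard Gaussian $G\in V_n$ have density proportional to $\prod_{i<j}|\sigma_i-\sigma_j|^\beta\prod_je^{-\sigma_j}$. Hence, for $s>-1$,
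$$\mathbb E|\operatorname{Det}G|^{2s}=\prod_{j=0}^{n-1}\frac{\Gamma(1+\theta j+s)}{\Gamma(1+\theta j)}.\tag{2.1}$$

### 2.1 Integration over invariant subspaces

Fix $k$. For $a,b\in V_k$ with $b$ invertible, let $u=(u_1,\dots,u_k)$ be the zeros of $z\mapsto\operatorname{Det}(a-zb)$, and put
$$Z=b^{-1}a,\qquad D_i^0=(Z-u_i)b^{-1}\in V_k.$$
For a symmetric Borel function $\phi\ge0$ on $\mathbb C^k$, we write $\sum\phi$ for its sum over all $k$-element subsets of a point configuration.

**Proposition 2.1.** *Let $A\in V_N$ be a standard Gaussian. Let*
$$B=\begin{pmatrix}b&\varepsilon Y^T\\Y&B_2\end{pmatrix}\in V_N,\qquad b\in V_k,$$
*be independent of $A$ and almost surely invertible, with a law invariant under unitary congruence. Then the zeros of $\operatorname{Det}(A-zB)$ satisfy*
$$\mathbb E\sum\phi=\gamma_N\,\mathbb E\int_{V_k}\phi(u)\,e^{-\|a\|^2-2\|YZ\|^2}\prod_{i=1}^k\big|\operatorname{Det}(G-u_iB_2-\varepsilon YD_i^0Y^T)\big|^{2\beta}\,da,\tag{2.2}$$
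*where $G\in V_{N-k}$ is an independent standard Gaussian and*
$$\gamma_N=(2/\iota)^{\beta k(N-k)}\prod_{l=0}^{\iota k-1}\frac{l!}{(\iota(N-k)+l)!}.$$

*Proof.* Condition on $B$. The zeros are almost surely simple. The eigenspaces of $B^{-1}A$ then have dimension $\iota$ and are mutually orthogonal for the bilinear form $B$. So $k$-element sets of zeros correspond bijectively to invariant subspaces $W$ of dimension $\iota k$ on which $B$ is nondegenerate.

We count these subspaces with the Kac–Rice formula [18] on the Grassmannian. It has complex dimension $m=\beta k(N-k)$ and volume $\pi^m\prod_{l<\iota k}l!/(\iota(N-k)+l)!$. After averaging over $B$, the Kac–Rice density is the same at all $W$. It suffices to compute it at the span of the first $\iota k$ basis vectors.

Let $a,A_1,A_2$ be the blocks of $A$ in the positions of $b,Y,B_2$. The column space of $\binom 1X$ is invariant exactly when
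$$F(X)=A_1+A_2X-(Y+B_2X)(b+\varepsilon Y^TX)^{-1}(a+\varepsilon A_1^TX)$$
vanishes. The entries of $A_1$ have variance $\iota/2$. So, given $a$, the density of $F(0)=A_1-YZ$ at zero is $(2/(\iota\pi))^me^{-2\|YZ\|^2}$.

Put $T=Yb^{-1}$. When $F(0)=0$, the derivative of $F$ at $0$ is
$$X\mapsto(A_2-TaT^T)X-(B_2-TbT^T)XZ.$$
Each $u_i$ is an eigenvalue of $Z$ of multiplicity $\iota$. The determinant of this map is therefore $\prod_i\operatorname{Det}\big(A_2-u_iB_2-T(a-u_ib)T^T\big)^{\beta}$, and the real Jacobian is its squared modulus. Since $T(a-u_ib)T^T=\varepsilon YD_i^0Y^T$, we obtain (2.2) with $G=A_2$. ∎

### 2.2 Duality

The next identity is of the type found in [5–8]. We need it with different sources and correlated Gaussians, so we include the proof.

Let $p\ge1$ and $q=2p/\iota$, and view $q\times q$ matrices as $p\times p$ arrays of blocks of size $2/\iota$. Let $\Omega$ be the direct sum of $p$ copies of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ if $\beta=1$, and the identity if $\beta=4$. The space
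$$\mathcal M=\{Q\in\mathbb C^{q\times q}:\bar Q=\Omega Q\Omega^{-1}\}$$
consists of the quaternion matrices if $\beta=1$ and of the real matrices if $\beta=4$. Under $\mathbb E$, the matrix $Q\in\mathcal M$ has density proportional to $e^{-\|Q\|^2}$. Put $Q^\sharp=\Omega Q^T\Omega^{-1}$, which equals $Q^*$ on $\mathcal M$. For $D=(D_1,\dots,D_p)\in V_n^p$, let $\mathbf D=\bigoplus_i1_{2/\iota}\otimes D_i$.

**Lemma 2.2.** *There is a unique polynomial $\Phi$ in the entries of $Q\in\mathbb C^{q\times q}$, $D$ and $\bar D$ such that*
$$\Phi(Q;D)^2=\det\begin{pmatrix}\mathbf D&-Q\otimes1\\Q^\sharp\otimes1&\mathbf D^*\end{pmatrix},\qquad\Phi(Q;0)=(\det Q)^{\iota n}.\tag{2.3}$$
*Let $G_i=\sum_lv_{il}G^{(l)}$, where the $G^{(l)}\in V_n$ are independent standard Gaussians, and put $c_{ij}=\sum_lv_{il}\bar v_{jl}$. Let $Q^c$ be obtained by multiplying block $(i,j)$ of $Q$ by a square root of $c_{ij}$. Then*
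$$\mathbb E\prod_{i=1}^p|\operatorname{Det}(G_i+D_i)|^2=\mathbb E\,\Phi(Q^c;D).$$

*Proof.* Up to sign, $\prod_i\operatorname{Det}(G_i+D_i)=\operatorname{Pf}\big(\Omega(\mathbf G+\mathbf D)\big)$, where we omit factors $\otimes1$. Write this Pfaffian and its conjugate as Grassmann integrals over $q\times\iota n$ arrays $\psi$ and $\chi$.

A standard Gaussian has $\mathbb E\,G_{jl}\bar G_{j'l'}=\frac\iota2(\delta_{jj'}\delta_{ll'}+\varepsilon\delta_{jl'}\delta_{lj'})$. Averaging over the $G_i$ therefore produces the factor
$$\exp\Big(-\frac\iota4\sum c_{\alpha\alpha'}\Omega_{\alpha\gamma}\Omega_{\alpha'\gamma'}(\psi\chi^T)_{\alpha\alpha'}(\psi\chi^T)_{\gamma\gamma'}\Big),$$
with $c$ constant on blocks. Since $\mathbb E\,Q_{\alpha\alpha'}Q_{\gamma\gamma'}=\frac\iota2\Omega_{\alpha\gamma}\Omega_{\alpha'\gamma'}$, this factor equals $\mathbb E\exp\big(i\sum Q^c_{\alpha\alpha'}(\psi\chi^T)_{\alpha\alpha'}\big)$. The Grassmann integral is now
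$$\pm\operatorname{Pf}\begin{pmatrix}\Omega\mathbf D&iQ^c\\-i(Q^c)^T&\Omega\bar{\mathbf D}\end{pmatrix}.$$

Multiply the first block column by $\Omega^{-1}$, the second block row by $i\Omega$, and the second block column by $i$. As $\Omega\bar{\mathbf D}=-\Omega^{-1}\mathbf D^*$, we get the matrix in (2.3), evaluated at $Q^c$. So $\Phi$ exists, and the claimed identity holds up to a unimodular constant independent of $c$ and $D$. Both sides are positive when $D=0$ and $c\equiv1$, so the constant is $1$. ∎

Several properties follow from (2.3) and uniqueness. The polynomial $\Phi$ is homogeneous of degree $2pn$. It is invariant under simultaneous unitary congruence of the $D_i$, which includes $D\mapsto-D$. It is multiplicative under $D_i=D_i'\oplus D_i''$. For $p=1$ the matrix $H=QQ^*$ is a scalar, and
$$\mathbb E|\operatorname{Det}(G+D)|^2=\mathbb E\det(H+DD^*)^{1/\iota}.\tag{2.4}$$

### 2.3 Set up

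From here until the end of Section 3 we take $p=\beta k$, so that $q=2\iota k$. A $k$-tuple inserted in $\Phi$ has each entry repeated $\beta$ times. For $D\in V_k^k$, Fischer's inequality applied to the Gram matrix of the rows in (2.3) gives
$$|\Phi(Q;D)|\le C(1+\|Q\|)^{2\beta k^2}\Psi(D),\qquad\Psi(D)=\prod_{i=1}^k\det(1+D_iD_i^*)^\iota.\tag{2.5}$$

The Hermitian elements of $\mathcal M$ form a real vector space $\mathcal H$ of dimension $d'=q(q-\varepsilon)/2$. Normalize its Lebesgue measure by $\int e^{-\operatorname{tr}h^2/2}dh=1$. Let $dU$ be the Haar probability measure on the unitary elements of $\mathcal M$, a group equal to $USp(2k)$ or $O(4k)$. In polar coordinates $Q=H^{1/2}U$,
$$dQ=(\det H)^{\varepsilon/2}\,dH\,dU$$
is a Lebesgue measure on $\mathcal M$. With $\mathbf u=\operatorname{diag}(u_1,\dots,u_k)\otimes1_{2\iota}$, define
$$\begin{aligned}J^{\rm bulk}(u;D)&=\int e^{\operatorname{tr}(\mathbf uU\bar{\mathbf u}U^*)}\Phi(U;D)\,dU,\\
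J^{\rm edge}(u;D)&=\int_{\mathcal M}e^{-\frac12\operatorname{tr}\left[(QQ^*)^2+2QQ^*\mathbf u+2Q^*Q\bar{\mathbf u}+\mathbf u^2+\bar{\mathbf u}^2\right]}\Phi(Q;D)\,dQ.\end{aligned}\tag{2.6}$$

Let $L=\theta N$ and $M_N=\mathbb E|\operatorname{Det}G|^{2\beta k}$ for $G\in V_{N-k}$. By (2.1), with $n=N-k$,
$$M_N=2^{-kn}\prod_{l=1}^k\frac{(n+2l-1)!}{(2l-1)!}\quad(\beta=1),\qquad M_N=\prod_{l=0}^{2k-1}\frac{(2n+2l)!}{(2l)!}\quad(\beta=4).$$
Consequently
$$\gamma_NM_N\sim\alpha_kL^{d_k},\qquad\alpha_k=\begin{cases}2^{d_k}\prod_{l=1}^k\frac{(l-1)!}{(2l-1)!},&\beta=1,\\[2pt]\prod_{l=0}^{2k-1}\frac{l!}{(2l)!},&\beta=4.\end{cases}\tag{2.7}$$

The limits in Theorem 1.1 are the symmetric functions determined by
$$\begin{aligned}\int\phi\,R_k^{\rm bulk}&=k!\,\alpha_k\iint_{V_k^2}\phi(u/\sqrt\theta)\,e^{-\|b\|^2-2\|Z\|^2}J^{\rm bulk}(u;D^0)\,da\,db,\\
\int\phi\,R_k^{\rm edge}&=k!\,\alpha_k\iint_{V_k^2}\phi(u/\sqrt\theta)\,e^{-2\|Z-b^*b/2\|^2}J^{\rm edge}\big(u;(D_i^0-b^*)_i\big)\,da\,db.\end{aligned}\tag{2.8}$$

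By rotation invariance it is enough to study the Gaussian ensemble near $\sqrt N\zeta$ for a fixed $\zeta\in[0,1]$. Put
$$x=\zeta\sqrt L,\qquad\eta=\sqrt{L-x^2},\qquad\lambda=\begin{cases}\eta,&\zeta<1,\\L^{1/4},&\zeta=1.\end{cases}$$
We describe a point $\sqrt N\zeta+w$ of the Gaussian ensemble, or a point $w$ of the spherical ensemble, by the coordinate $u=\sqrt\theta\,w$.

**Proposition 2.3.** *In these coordinates the following formulas hold for large $N$, with $o(1)$ independent of $\phi$.*

*(a) For the Gaussian ensemble,*
$$\mathbb E\sum\phi=(\alpha_k+o(1))\iint_{b^*b<\lambda^2}\phi(u)\,e^{\mathcal E_N}J_N(u;D_N)\,da\,db.$$
*Here $R=b^*b/\lambda^2$, $S=(1-R)^{1/2}$, $P=R(2-R)^{-1}$, $L_0=\theta(N-2k+1)-1$, and*
$$\begin{aligned}\mathcal E_N&=-\|(2-R)^{1/2}(Z-xP)\|^2+2x^2\operatorname{tr}P-2L_0\operatorname{tr}\operatorname{artanh}P,\\
D_{N,i}&=SD_i^0S^T-(x+u_i)\lambda^{-2}b^*,\\
J_N(u;D)&=\frac{(L/\lambda^2)^{2d_k}}{M_N}\,e^{-2kx^2-4x\operatorname{Re}\sum u_i}\;\mathbb E\Big[\Phi\big(Q;((x+u_i)e_1)_i\big)^{N-2k}\Phi(Q;\lambda D)\Big].\end{aligned}$$

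*(b) For the spherical ensemble,*
$$\mathbb E\sum\phi=(\alpha_k+o(1))\iint\phi(u)\,e^{-\|b\|^2-\|a\|^2/L}\,\mathbb E\Big[e^{-2\|YZ\|^2}\hat J_N\big(u;(SD_i^0S^T)_i\big)\Big]\,da\,db.$$
*Here $Y$ is an $\iota(N-k)\times\iota k$ matrix of independent complex Gaussians of variance $\iota/(2L)$, $S=(Y^*Y)^{1/2}$, and*
$$\hat J_N(u;D)=M_N^{-1}\,\mathbb E\big[(\det Q^c)^{\iota(N-2k)}\Phi(Q^c;\sqrt LD)\big],\qquad c_{ij}=1+u_i\bar u_j/L,$$
*with principal square roots.*

*Proof.* (a) The law of the zeros of $\operatorname{Det}(A-ze_N)$ does not change if $e_N$ is replaced by $B=v^Te_Nv$, with $v$ an independent Haar unitary. The corner $b$ of $B$ has density proportional to $\det(1-b^*b)^{L_0/\iota}$ on $b^*b<1$. This is the law of a reflection block in the circular ensembles [15, 16]. Rescaling $b$ by $\sqrt L$ shows that the normalizing factor is asymptotic to $L^{d_k}$.

For the moment let $R=b^*b$ and $S=(1-R)^{1/2}$. Since $B$ is unitary, a congruence in the last $\iota(N-k)$ coordinates makes $Y=\binom S0$. The relations $\varepsilon b^*Y^T+Y^*B_2=0$ and $b^*S^T=Sb^*$ then give $B_2=(-\varepsilon b^*)\oplus B'$. The matrix $B'\in V_{N-2k}$ is unitary, so a further congruence turns it into $e_{N-2k}$.

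Now replace $a$ by $xb+a$ in (2.2). The matrix subtracted from $G$ becomes
$$\varepsilon\big[SD_i^0S^T-(x+u_i)b^*\big]\oplus(x+u_i)e_{N-2k}.$$
The exponent, including the density of $b$, becomes
$$-2\|x+Z\|^2+\|b(x+Z)\|^2+L_0\operatorname{tr}\log(1-R)=-2kx^2-4x\operatorname{Re}\sum u_i+\mathcal E_N.$$
Here we completed the square and used $\operatorname{tr}Z=\sum u_i$ and $\log(1-R)=-2\operatorname{artanh}P$. Apply Lemma 2.2 with $c\equiv1$, replace $(a,b)$ by $(a,b)/\lambda$, and use (2.7).

(b) Apply (2.2) with $B$ equal to $L^{-1/2}$ times a standard Gaussian. Its blocks are independent, and again we may rotate $Y$ to $\binom S0$. Apply Lemma 2.2 with $G_i=G-u_iB_2$, replace $(a,b)$ by $(a,b)/\sqrt L$, and use (2.7). ∎

The factor $\Psi(D^0)$ is singular where $\det b=0$. The next lemma controls it by using (2.2) in a small dimension.

**Lemma 2.4.** *If $m>6d_k$, then $\iint(1+\|b\|+\|Z\|)^{-m}\Psi(D^0)\,da\,db<\infty$.*

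*Proof.* The map $(a,b)\mapsto(s^2a,sb)$ multiplies $b$ and $Z$ by $s$, fixes $D^0$, and has Jacobian $s^{6d_k}$. So it suffices to show that $\Psi(D^0)$ is integrable over $\{\|b\|\le1,\ \|Z\|\le1\}$.

Use (2.2) with $N=2k$, $\phi=1$ and $B$ a standard Gaussian. The left side is $\binom{2k}k$. Restrict the right side to the set above, and to the event that $\|B_2\|\le1$ and the singular values of the square matrix $Y$ lie in $[1,2]$. There the Gaussian weights are bounded below, and the matrices $D_i=u_iB_2+\varepsilon YD_i^0Y^T$ satisfy $\Psi(D)\ge c\,\Psi(D^0)$.

For polynomials of bounded degree in a fixed number of variables, compactness shows that the Gaussian $L^2$ norm of a product is at least a constant times the product of the norms. Together with (2.4) this gives
$$\mathbb E_G\prod_i|\operatorname{Det}(G-D_i)|^{2\beta}\ge c\prod_i\det(1+D_iD_i^*)^{\beta/\iota}=c\,\Psi(D).$$
The required integral is therefore at most a constant times $\binom{2k}k$. ∎

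## 3. Steepest descent analysis

In this section $u$ stays in a compact subset of $\mathbb C^k$. The constants $C,c>0$ may depend on that set, on $k$ and on $\zeta$.

### 3.1 A saddle manifold collapsing to a point

The phase of $J_N$ is $\operatorname{tr}[L\log(x^2+QQ^*)-QQ^*]$. It is maximal on the manifold $QQ^*=\eta^2$, which shrinks to $Q=0$ at the edge.

**Proposition 3.1.** *For large $N$ and all $D\in V_k^k$, both $|J_N(u;D)|$ and $|\hat J_N(u;D)|$ are at most $C\Psi(D)$. Locally uniformly in $D$,*
$$J_N\to J^{\rm bulk}\ \ (\zeta<1),\qquad J_N\to J^{\rm edge}\ \ (\zeta=1),\qquad\hat J_N\to J^{\rm bulk}.$$

*Proof.* Write
$$H=QQ^*=\eta^2+\sqrt L\,h,\qquad\tilde H=Q^*Q=\eta^2+\sqrt L\,\tilde h,\qquad L_1=\theta(N-2k),$$
and let $\Gamma=(x^2+H)^{-1}$ and $\tilde\Gamma=(x^2+\tilde H)^{-1}$.

*The main region.* Suppose that $H\ge\eta^2/2$, which is no restriction if $\zeta=1$. Then $x^2+H\ge L/2$, and the matrix
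$$X=\begin{pmatrix}x&-Q\\Q^*&x\end{pmatrix}^{-1}\begin{pmatrix}\mathbf u&0\\0&\bar{\mathbf u}\end{pmatrix}=\begin{pmatrix}x\Gamma\mathbf u&Q\tilde\Gamma\bar{\mathbf u}\\-Q^*\Gamma\mathbf u&x\tilde\Gamma\bar{\mathbf u}\end{pmatrix}$$
has norm $O(L^{-1/2})$. By (2.3),
$$\Phi\big(Q;((x+u_i)e_1)_i\big)^{N-2k}=\exp\big(L_1\operatorname{tr}\log(x^2+H)+L_1\operatorname{tr}\log(1+X)\big).$$
The sign is fixed by continuity, first in $x$ and then in $u$.

Expand $\log(1+X)$ to second order. The remainder contributes $O(L^{-1/2})$ to the exponent. In the first-order term use $\operatorname{tr}\mathbf u=2\sum u_i$ and $L_1\Gamma=1-(\sqrt Lh+2k\theta)\Gamma$, and the same identity for $\tilde\Gamma$. We obtain
$$e^{-\operatorname{tr}H}\,\Phi\big(Q;((x+u_i)e_1)_i\big)^{N-2k}=L^{2kL_1}e^{-2k\eta^2+4x\operatorname{Re}\sum u_i}\,e^{T_N},\tag{3.1}$$
where, for bounded $h$,
$$T_N=-\frac12\operatorname{tr}h^2-\zeta\operatorname{tr}(h\mathbf u+\tilde h\bar{\mathbf u})-\frac{\zeta^2}2\operatorname{tr}(\mathbf u^2+\bar{\mathbf u}^2)+\frac1L\operatorname{tr}(\mathbf uQ\bar{\mathbf u}Q^*)+o(1).\tag{3.2}$$

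For $s\ge-\frac12$ we have $\log(1+s)-s\le-c\min(s^2,|s|)$. So throughout the main region the same expansion gives
$$\operatorname{Re}T_N\le C(1+\|h\|)-c\min(\|h\|^2,\sqrt L\|h\|).$$
For large $N$ this is at most $C'-\|h\|$. Also $\|Q/\lambda\|^2\le C(1+\|h\|)$. With (2.5), these bounds justify dominated convergence below and give the estimate $C\Psi(D)$.

*The remaining region.* Let $\zeta<1$, and suppose that $H$ has an eigenvalue below $\eta^2/2$. Weyl's inequality for singular values bounds the modulus of the left side of (3.1) by
$$\exp\operatorname{tr}\big[2L_1\log\big((x^2+H)^{1/2}+C\big)-H\big].$$
The scalar function in brackets has maximum $L_1\log L-\eta^2+O(\sqrt N)$. It is smaller by $cN$ on $[0,\eta^2/2]$, and it is below $-H/2$ for $H\ge L^2$. So this region contributes $O(e^{-cN})\Psi(D)$ to $J_N$.

*The limits.* If $\zeta<1$, use the variables $(h,U)$. Then $Q/\lambda\to U$, $\tilde h=U^*hU$, and $dQ=(1+o(1))\lambda^{\varepsilon q}L^{d'/2}dh\,dU$. The matrix $\mathbf u+U\bar{\mathbf u}U^*$ lies in the complexification of $\mathcal H$. Hence integration over $h$ turns the exponent (3.2) into
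$$\frac{\zeta^2}2\operatorname{tr}(\mathbf u+U\bar{\mathbf u}U^*)^2-\frac{\zeta^2}2\operatorname{tr}(\mathbf u^2+\bar{\mathbf u}^2)+(1-\zeta^2)\operatorname{tr}(\mathbf uU\bar{\mathbf u}U^*)=\operatorname{tr}(\mathbf uU\bar{\mathbf u}U^*).$$
If $\zeta=1$, use the variable $Q/\lambda$. The Jacobian is $\lambda^{q^2}=\lambda^{\varepsilon q}L^{d'/2}$, and (3.2) tends to the exponent of $J^{\rm edge}$.

In both cases $\Phi(Q;\lambda D)=\lambda^{2\beta k^2}\Phi(Q/\lambda;D)$, and $\varepsilon q+2\beta k^2=4d_k$. The expectation in $J_N$ therefore equals
$$\mathcal N\,\lambda^{4d_k}e^{2kx^2+4x\operatorname{Re}\sum u_i}\big(J+o(1)\big),\qquad\mathcal N=\frac{L^{2kL_1+d'/2}e^{-2kL}}{\int e^{-\|Q\|^2}dQ},$$
where $J$ is the appropriate function in (2.6). For $\zeta=0$, $u=0$ and $D=0$, this expectation is $M_N$ by Lemma 2.2, and $J=1$. So $M_N\sim\mathcal NL^{2d_k}$, which proves the claims about $J_N$.

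*The spherical case.* Use the same argument with $x=0$. We have $Q^c=Q+\mathbf uQ\bar{\mathbf u}/(2L)+O(\|Q\|L^{-2})$. In the main region, $(\det Q^c/\det Q)^{\iota(N-2k)}$ is thus bounded by $e^{C\|Q\|/\sqrt L}$. For fixed $(h,U)$ it tends to $e^{\operatorname{tr}(\mathbf uU\bar{\mathbf u}U^*)}$, while $Q^c/\sqrt L\to U$. For $\|Q\|\le L$, the singular values of $Q^c$ exceed those of $Q$ by at most $C$, so the remaining region is negligible as before. The region $\|Q\|>L$ is negligible because of the Gaussian weight. ∎

### 3.2 The outer weight

**Lemma 3.2.** *We have $\mathcal E_N\le C-c(\|Z\|^2+\|b\|^2)$. For fixed $(a,b)$,*
$$\mathcal E_N\to-2\|Z\|^2-\|b\|^2\quad(\zeta<1),\qquad\mathcal E_N\to-2\|Z-b^*b/2\|^2\quad(\zeta=1).$$

*Proof.* For fixed $b$ we have $P=b^*b/(2\lambda^2)+O(\lambda^{-4})$. Since $L_0=L+O(1)$ and $L\lambda^{-6}\to0$, the last two terms of $\mathcal E_N$ sum to $-2\eta^2\operatorname{tr}P+o(1)$. This gives the limits.

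Put $\Xi=\|Z-xP\|$. From $2-R\ge1$, $\operatorname{artanh}P\ge P$ and $0\le P\le1$ we get
$$\mathcal E_N\le C-\Xi^2-2\eta^2\operatorname{tr}P.$$
Since $\operatorname{tr}Z=\sum u_i$ is bounded, $x\operatorname{tr}P\le C(1+\Xi)$. As $P\ge0$, it follows that $\|Z\|\le C(1+\Xi)$. Finally, $\|b\|^2\le2\lambda^2\operatorname{tr}P$, and $\lambda^2$ equals either $\eta^2$ or $x$. ∎

### 3.3 A saddle point meeting a pole

**Lemma 3.3** ($\beta=4$, $L=2N$)**.** *Let $y=L+\sqrt Ls$. Then $\mathcal Q(y)\to\frac12\operatorname{erfc}(s/\sqrt2)$ locally uniformly in $s\in\mathbb R$. For $s\ge0$,*
$$\mathcal Q(y)\le(y/L)^Le^{L-y}\le(1+s)e^{-s}.$$

*Proof.* With a small loop around the origin,
$$\mathcal Q(y)=-\frac{e^{-y}}{2\pi i}\oint\frac{e^{yv-L\log v}}{v-1}\,dv.$$
The saddle point $v=L/y$ approaches the pole $v=1$. This is the integral treated in the case $\tau=0$ of [1, Section III], where it is shown to equal $\frac12\operatorname{erfc}(s/\sqrt2)+O(L^{-1/2})$ for bounded $s$.

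The first inequality follows from $y^j\le(y/L)^LL^j$ for $j<L$. The second holds because $L\log(1+s/\sqrt L)-\sqrt Ls$ decreases in $L$. ∎

## 4. Explicit expressions at finite $N$

### 4.1 Mehler's formula and the form factor

The space $V_N$ is the complexification of the Jordan algebra of real symmetric or quaternion Hermitian matrices. We quote some of its harmonic analysis [14, Chapters XI, XII and XV].

Under unitary congruence, the holomorphic polynomials on $V_N$ split into inequivalent irreducible spaces $\mathcal P_m$. These are indexed by partitions $m$ with at most $N$ parts, and $\mathcal P_m$ is homogeneous of degree $|m|$. Let $K_m$ be the reproducing kernel of $\mathcal P_m$ for the Gaussian inner product, so that $e^{\operatorname{tr}XY^*}=\sum_mK_m(X,Y)$. Put
$$e=e_N,\qquad\nu=1+\theta(N-1),\qquad(s)_m=\prod_i\prod_{j=0}^{m_i-1}\big(s+j-\theta(i-1)\big),$$
and let $M(s)=\mathbb E|\operatorname{Det}A|^{2s}$. The following identities hold.

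- **(F1)** If $U=v^Tev$ with $v$ a Haar unitary, then $\mathbb E|f(U)|^2=\mathbb E|f(A)|^2/(\nu)_m$ for $f\in\mathcal P_m$. In particular, $\dim\mathcal P_m=(\nu)_mK_m(e,e)$.
- **(F2)** $\operatorname{Det}(e-X)^{-s}=\sum_m(s)_mK_m(X,e)$ for $X$ near $0$.
- **(F3)** $\mathbb E\big[|\operatorname{Det}A|^{2s}K_m(A,A)\big]=M(s)(\nu+s)_mK_m(e,e)$ for $s>-1$.
- **(F4)** (Kummer's relation) $e^{-\|X\|^2}\sum_m\frac{(\nu+s)_m}{(\nu)_m}K_m(X,X)=\sum_m(-1)^{|m|}\frac{(-s)_m}{(\nu)_m}K_m(X,X)$.

**Proposition 4.1.** *Let $0\le t\le1$ and $A'=\sqrt tA+\sqrt{1-t}\,B$. Then*
$$\mathcal C(t):=\operatorname{Cov}\big(\log|\operatorname{Det}A|^2,\log|\operatorname{Det}A'|^2\big)=\sum_{n\ge1}\frac{\kappa_N(n)}{n^2}t^n.$$

*Proof.* Let $f$ be real and square integrable. In orthonormal coordinates, write $\mathbb Ef(A+X)=\sum f_{\alpha\gamma}X^\alpha\bar X^\gamma$. The numbers $f_{\alpha\gamma}$ are the coefficients of $f$ in complex Hermite polynomials, and Mehler's formula reads
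$$\mathbb Ef(A)f(A')=\sum_{\alpha,\gamma}t^{(|\alpha|+|\gamma|)/2}\alpha!\,\gamma!\,|f_{\alpha\gamma}|^2.$$
If $\mathbb Ef(A+X)=\sum_mc_mK_m(X,X)$, the right side becomes $\sum_mt^{|m|}c_m^2\dim\mathcal P_m$.

Take first $f=|\operatorname{Det}|^{2s}$. A shift of the Gaussian, Schur's lemma and (F3) give
$$\mathbb Ef(A+X)=e^{-\|X\|^2}\,\mathbb E\big[f(A)|e^{\operatorname{tr}AX^*}|^2\big]=M(s)e^{-\|X\|^2}\sum_m\frac{(\nu+s)_m}{(\nu)_m}K_m(X,X).$$
By (F4), $c_m=(-1)^{|m|}M(s)(-s)_m/(\nu)_m$.

Each $c_m$ is the Gaussian integral of $f$ against a polynomial, so we may differentiate at $s=0$. Put $q_m=\frac d{ds}(s)_m|_{s=0}$. For $f=\log|\operatorname{Det}|^2$ and $m\ne0$ we find $c_m=\pm q_m/(\nu)_m$. Grouping by total degree,
$$\mathcal C(t)=\sum_{n\ge1}t^n\sum_{|m|=n}\frac{q_m^2K_m(e,e)}{(\nu)_m}.\tag{4.1}$$

Differentiating (F2) at $s=0$ gives $\frac1n\operatorname{tr}(e^{-1}X)^n=\sum_{|m|=n}q_mK_m(X,e)$. Different spaces $\mathcal P_m$ are orthogonal for the law of $U$. So (F1) identifies the inner sum in (4.1) with $n^{-2}\,\mathbb E|\operatorname{tr}(e^{-1}U)^n|^2$. The matrix $e^{-1}U$ belongs to the circular orthogonal or symplectic ensemble, so this equals $\kappa_N(n)/n^2$. ∎

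### 4.2 The self-dual density

**Proposition 4.2** ($\beta=4$)**.** *Let $n=N-1$ and $x=|z|^2$, and put $F(x)=\mathbb E|\operatorname{Pf}(G-ze_n)|^4$ for a standard Gaussian $G\in V_n$. The zeros of $\operatorname{Pf}(A-ze_N)$ have density*
$$\frac{e^{-x}}{\pi(2N-1)!}\Big(NF(x)-\frac x2F'(x)\Big).\tag{4.2}$$
*Moreover,*
$$2xF'(x)=(2N-1+x)F(x)-(2N-1)!\,e^x\mathcal Q(x).\tag{4.3}$$

*Proof.* Consider the equation $(A-ze_N)v=0$ on $\mathbb{CP}^{2N-1}\times\mathbb C$. It imposes $2N-1$ conditions, because $v^T(A-ze_N)v=0$ identically. Its solutions form one projective line, of area $\pi$, over each zero. We compute their expected area by the Kac–Rice formula.

The space $\mathbb{CP}^{2N-1}$ has volume $\pi^{2N-1}/(2N-1)!$. By symplectic invariance we may take $v$ to be the first basis vector. The density of $(A-ze_N)v$ at zero is then $\pi^{1-2N}e^{-x}$. The derivative in $(v,z)$ is
$$\begin{pmatrix}0&-w^T&1\\w&X&0\end{pmatrix},\qquad X=G-ze_n,$$
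with $w\in\mathbb C^{2n}$ an independent standard Gaussian vector.

The maximal minor omitting the last column vanishes, since it is antisymmetric of odd size. By Cauchy–Binet, the normal Jacobian is $\det(XX^*+ww^*)$. Its average over $w$ is
$$|\operatorname{Pf}X|^4\big(1+\operatorname{Tr}(XX^*)^{-1}\big)=\Big(1+\frac12\sum_{i<j}\partial_{ij}\bar\partial_{ij}\Big)|\operatorname{Pf}X|^4.$$
If $G$ is given variance $\sigma$, then $\mathbb E|\operatorname{Pf}X|^4=\sigma^{2n}F(x/\sigma)$. Under the expectation, the Laplacian above acts as $\partial_\sigma$. The expected Jacobian is therefore $(n+1)F-xF'/2$, which proves (4.2).

Lemma 2.2 with $p=2$ gives $F(x)=\mathbb E\det(x+QQ^T)^n$, with $Q$ a real $2\times2$ standard Gaussian matrix. By the Wishart eigenvalue density, $s=\operatorname{Tr}QQ^T$ and $\delta=|\det Q|$ have joint density $\frac12e^{-s/2}$ on $0\le2\delta\le s$. Thus $F=\mathbb E\,g^n$ with $g=x^2+xs+\delta^2$, and
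$$2x\,\partial_xg^n=2n\,g^n-\delta\,\partial_\delta g^n+2x\,\partial_sg^n.$$
Integrate the last two terms by parts. On the boundary $s=2\delta$ we have $g=(x+\delta)^2$, so
$$2xF'=(2n+1+x)F-\int_0^\infty(x+\delta)^{2n+1}e^{-\delta}\,d\delta.$$
This is (4.3). ∎

### 4.3 The number of points in a disc

**Lemma 4.3.** *Let $n_r$ be the number of points of the spherical ensemble in $|z|\le r$. Then $\sup_N\mathbb E\,2^{n_r}<\infty$.*

*Proof.* Put $f(z)=\operatorname{Det}(A-zB/\sqrt N)/\operatorname{Det}A$. By Jensen's formula, $2^{n_r}$ is at most the mean of $|f|$ over $|z|=2r$. So it suffices to bound $\mathbb E|f(z)|$ on that circle.

Let $\sigma_1<\dots<\sigma_N$ be the squared singular values of $A$, and let $\mathsf e_j$ denote the elementary symmetric polynomials. By (2.4) and (2.1),
$$\mathbb E\big[|f(z)|^2\,\big|\,A\big]=\sum_j\Big(\frac{4r^2}N\Big)^j\,\mathsf e_j(1/\sigma)\prod_{i=0}^{j-1}(1+\theta i).$$

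The joint density of the $\sigma_j$ shows that $N\sigma_1$ is a standard exponential variable. It is independent of the differences $\mu_j=\sigma_{j+1}-\sigma_1$, whose density is proportional to $\prod_{i<j}|\mu_i-\mu_j|^\beta\prod_j\mu_j^\beta e^{-\mu_j}$. The Laguerre case of Aomoto's integral [15] gives
$$\mathbb E\,\mathsf e_j(1/\mu)=\binom{N-1}j\prod_{i=0}^{j-1}(\beta+\theta i)^{-1}.$$
Since $\mathsf e_j(1/\sigma)\le\mathsf e_j(1/\mu)+\sigma_1^{-1}\mathsf e_{j-1}(1/\mu)$, we obtain
$$\mathbb E\big[|f(z)|^2\,\big|\,\sigma_1\big]\le C_r\Big(1+\frac1{N\sigma_1}\Big).$$
The square root of the right side has a finite expectation that does not depend on $N$. ∎

## 5. Proof of the main theorems

*Proof of Theorem 1.1.* Restrict the integrals in Proposition 2.3 to those $(a,b)$ for which $u$ lies in a fixed compact set.

In part (a) of that proposition, $D_{N,i}\to D_i^0$ if $\zeta<1$, and $D_{N,i}\to D_i^0-b^*$ if $\zeta=1$. Since $0\le S\le1$ and $|x+u_i|\le C\lambda^2$, Weyl's inequality gives $\Psi(D_N)\le C(1+\|b\|)^C\Psi(D^0)$. By Proposition 3.1 and Lemma 3.2, the integrands converge pointwise to those of (2.8). They are bounded by $Ce^{-c(\|b\|^2+\|Z\|^2)}\Psi(D^0)$, which is integrable by Lemma 2.4.

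In part (b), $S\to1$ in probability, and all moments of $\|S\|$ are bounded. Moreover,
$$\mathbb E\,e^{-4\|YZ\|^2}=\det(1+2ZZ^*/L)^{-\iota(N-k)}\le C_m(1+\|Z\|)^{-2m}$$
for every fixed $m$ and all large $N$. By Cauchy–Schwarz and Proposition 3.1, the integrand is bounded by $Ce^{-\|b\|^2}(1+\|Z\|)^{-m}\Psi(D^0)$. It converges pointwise to the bulk integrand of (2.8), and Lemma 2.4 applies again.

In each case the integrands converge in $L^1(da\,db)$. Their images under $(a,b)\mapsto u$ therefore converge in total variation on compact sets. In particular, the limit measures have densities. This proves (ii), and it proves (i) for $z\in[0,1)$ and for the spherical ensemble. The case $z=0$ shows that $R_k^{\rm bulk}$ is rotation invariant, which gives (i) for all $|z|<1$.

Finally,
$$\mathbb E\,2^{n_r}=\sum_{k\ge0}\frac1{k!}\int_{\{|w|\le r\}^k}\hat\rho_N^{(k)}.$$
By L emma 4.3, $\int_{\{|w|\le r\}^k}R_k^{\rm bulk}\le C_r\,k!$ for all $k$. The limiting $m$-th moment of a compactly supported linear statistic is thus at most $C^mm!$, so its moment problem is determinate. The method of moments gives convergence in law of all continuous, compactly supported linear statistics, and hence of the point processes. By uniform integrability the limit has correlation functions $R_k^{\rm bulk}$, and by determinacy it is the only such process. ∎

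*Proof of Theorem 1.3.* Divide all coordinates by $\sqrt N$. Put
$$d\mu=\frac{d^2z}{\pi(1+|z|^2)^2},\qquad\mathcal L=(1+|z|^2)^2\partial\bar\partial,\qquad A_z=\frac{A-zB}{\sqrt{1+|z|^2}}.$$
For smooth $\phi$ with compact support, the Poincaré–Lelong formula gives
$$\sum_j\phi(z_j)=N\int\phi\,d\mu+\int(\mathcal L\phi)\log|\operatorname{Det}A_z|^2\,d\mu.$$
Each $A_z$ is a standard Gaussian, so the intensity is $N\,d\mu$.

The correlation of $A_z$ and $A_w$ has modulus $\sqrt t$, and its phase does not affect $|\operatorname{Det}|$. By Proposition 4.1, the pair density with respect to $\mu\otimes\mu$ is $N^2+\mathcal L_z\mathcal L_w\mathcal C(t)$ off the diagonal.

By the rotational symmetry of the sphere, $\mathcal L_z$ and $\mathcal L_w$ both act on functions of $t$ as $\mathcal D=\partial_t\,t(1-t)\,\partial_t$. One sees this by taking $w=0$, where $t=(1+|z|^2)^{-1}$. Applying $\mathcal Dt^n=n^2t^{n-1}-n(n+1)t^n$ twice gives
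$$\mathcal D^2\mathcal C(t)=\sum_{n\ge1}n^2\big(\kappa_N(n+1)-2\kappa_N(n)+\kappa_N(n-1)\big)t^{n-1},$$
which is the stated formula. ∎

*Proof of Theorem 1.2.* By Theorem 1.1 it suffices to let $N\to\infty$ in Theorem 1.3. This gives $R_1^{\rm bulk}=1/\pi$ at once.

The circular form factors are classical; see [17]. For $\beta=1$,
$$\kappa_N(n)=\begin{cases}2n-n\sum_{m=1}^n\big(m+\frac{N-1}2\big)^{-1},&n\le N,\\[2pt]2N-n\sum_{m=1}^N\big(m+n-\frac{N+1}2\big)^{-1},&n\ge N.\end{cases}$$
For $\beta=4$,
$$\kappa_N(n)=\begin{cases}\frac n2+\frac n4\sum_{m=1}^n\big(N+\frac12-m\big)^{-1},&n\le2N,\\[2pt]N,&n\ge2N.\end{cases}$$
If $n/N\to\tau\notin\{0,1\}$, then $\kappa_N(n)/N\to\kappa(\tau)$, where
$$\kappa(\tau)=\begin{cases}2\tau-\tau\log(1+2\tau),&\tau\le1,\\2-\tau\log\frac{2\tau+1}{2\tau-1},&\tau\ge1\end{cases}\quad(\beta=1),\qquad\kappa(\tau)=\begin{cases}\frac\tau2-\frac\tau4\log|1-\tau|,&\tau\le2,\\1,&\tau\ge2\end{cases}\quad(\beta=4).$$

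The same formulas give $\kappa_N(n)/n\le C+C\log^+\big(N/(|n-N|+1)\big)$. Hence the Riemann sums converge, locally uniformly in $\operatorname{Re}y>0$:
$$\frac1N\,\mathcal C'\Big(1-\frac yN\Big)\to\Lambda(y):=\int_0^\infty\frac{\kappa(\tau)}\tau e^{-\tau y}\,d\tau.$$
These functions are holomorphic, so their derivatives converge too.

With $t=1-y/N$ we have $\mathcal D=N\partial_y\,y(1-y/N)\,\partial_y$. In Theorem 1.3, $N(1-t)\to|z-w|^2$. Therefore
$$g_\beta(y)=1-\big(y(y\Lambda)''\big)'=1+\int_0^\infty\tau^2\kappa''(\tau)e^{-\tau y}\,d\tau,\tag{5.1}$$
where $\kappa''$ is a distributional derivative. For the second equality, note that multiplication by $y$ corresponds to $\partial_\tau$, that $\partial_y$ corresponds to multiplication by $-\tau$, and that $\big(\tau^2(\kappa/\tau)'\big)'=\tau\kappa''$.

Let $\beta=1$. Then $\kappa$ is $C^1$ on $(0,\infty)$, and $\kappa''$ equals $-4(1+\tau)/(1+2\tau)^2$ on $(0,1)$ and $-8/(4\tau^2-1)^2$ on $(1,\infty)$. This gives the formula for $g_1$. At $y=0$ its two integrals equal $\frac23-\frac14\log3$ and $\frac13+\frac14\log3$, so $g_1(0)=0$. Since $-\tau^2\kappa''=\frac1{2\tau^2}+O(\tau^{-4})$ at infinity, $g_1(y)=\frac y2\log\frac1y+O(y)$ as $y\to0$.

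Let $\beta=4$. Then $\kappa$ is $C^1$ at $\tau=2$. With $\tau=1+s$, equation (5.1) becomes the finite-part integral
$$g_4(y)=1+\frac{e^{-y}}4\,\mathrm{f.p.}\!\int_{-1}^1\Big(\frac1{s^2}+\frac1s-1-s\Big)e^{-sy}\,ds.$$
Put $\operatorname{Shi}y=\int_0^ys^{-1}\sinh s\,ds$. The four terms integrate to
$$2y\operatorname{Shi}y-2\cosh y,\qquad-2\operatorname{Shi}y,\qquad-\frac{2\sinh y}y,\qquad\frac{2\cosh y}y-\frac{2\sinh y}{y^2}.$$
This gives the formula for $g_4$, and Taylor expansion gives $g_4(y)=\frac23y+O(y^2)$.

In both cases, Watson's lemma applied to (5.1) gives $g_\beta(y)-1\sim2\kappa''(0+)\,y^{-3}$ as $y\to\infty$. Here $\kappa''(0+)=-4$ for $\beta=1$, and $\kappa''(0+)=\frac12$ for $\beta=4$. ∎

*Proof of Theorem 1.4.* Since $F$ is a polynomial, integrating (4.3) from infinity gives
$$\frac{e^{-x}F(x)}{(2N-1)!}=\frac12\int_x^\infty\Big(\frac xy\Big)^{N-\frac12}e^{(y-x)/2}\mathcal Q(y)\frac{dy}y.$$
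Eliminate $F'$ from (4.2) by (4.3) and insert this expression. Passing to the Gaussian ensemble doubles the density and replaces $x$ by $2|z|^2$. The result is (1.2).

Now let $z=\sqrt N+\xi$ and $L=2N$. Write $x=L+\sqrt Ls_0$ and $y=L+\sqrt Ls$, so that $s_0\to2\sqrt2\,\xi$. For bounded $s$,
$$\Big(\frac xy\Big)^{N-\frac12}e^{(y-x)/2}=e^{(s^2-s_0^2)/4}+o(1),\qquad(2N+1-x)\frac{dy}y=(-s_0+o(1))\,ds.$$
Since $(x/L)^Le^{L-x}\le1$, Lemma 3.3 bounds the whole integrand by $C(1+s)^{1/2}e^{-s/2}$ for $s\ge0$. By that lemma and dominated convergence, (1.2) tends to
$$\frac14\operatorname{erfc}\Big(\frac{s_0}{\sqrt2}\Big)-\frac{s_0}8\int_{s_0}^\infty e^{(s^2-s_0^2)/4}\operatorname{erfc}\Big(\frac s{\sqrt2}\Big)\,ds,\qquad s_0=2\sqrt2\,\xi.$$
Replacing $s$ by $2\sqrt2\,s$ gives (1.3). ∎

## References

1. L. D. Molag, *Edge behavior of higher complex-dimensional determinantal point processes*, Ann. Henri Poincaré 24 (2023).
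2. R. Hamazaki, K. Kawabata, N. Kura, M. Ueda, *Universality classes of non-Hermitian random matrices*, Phys. Rev. Research 2 (2020), 023286.
3. M. B. Hastings, *Eigenvalue distribution in the self-dual non-Hermitian ensemble*, J. Stat. Phys. 103 (2001).
4. G. Akemann, G. Angermann, N. Aygün, A. Mielke, P. Päßler, C. Raitzig, T. Winkler, *Three non-Hermitian random matrix universality classes of complex edge statistics: Spacing ratios and distributions*, arXiv:2603.28457.
5. D.-Z. Liu, L. Zhang, *Duality in non-Hermitian random matrix theory*, Nucl. Phys. B 1004 (2024).
6. G. Akemann, N. Aygün, M. Kieburg, P. Päßler, *Complex symmetric, self-dual, and Ginibre random matrices: analytical results for three classes of bulk and edge statistics*, J. Phys. A 58 (2025).
7. P. J. Forrester, *Dualities for characteristic polynomial averages of complex symmetric and self dual non-Hermitian random matrices*, J. Phys. A 58 (2025).
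8. A. Kulkarni, K. Kawabata, S. Ryu, *Non-linear sigma models for non-Hermitian random matrices in symmetry classes AI† and AII†*, J. Phys. A 58 (2025).
9. G. Akemann, Y. V. Fyodorov, D. V. Savin, *Spectral density and eigenvector nonorthogonality in complex symmetric random matrices*, preprint (2025).
10. M. J. Crumpton, F. Mezzadri, *Interpolating non-Hermitian universality classes A and AI†: eigenvalue density and transition regime*, arXiv:2606.03447.
11. Z. Chen, Z. Xiao, S. Ryu, *Universal eigenvector statistics of non-Hermitian random matrices*, arXiv:2609.22079.
12. A. Maltsev, M. Osman, *Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries*, Probab. Theory Related Fields (2024).
13. M. Sodin, B. Tsirelson, *Random complex zeroes, I. Asymptotic normality*, Israel J. Math. 144 (2004).
14. J. Faraut, A. Korányi, *Analysis on Symmetric Cones*, Oxford University Press, 1994.
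15. P. J. Forrester, *Log-Gases and Random Matrices*, Princeton University Press, 2010.
16. C. W. J. Beenakker, *Random-matrix theory of quantum transport*, Rev. Mod. Phys. 69 (1997), 731.
17. F. Haake, M. Kuś, H.-J. Sommers, H. Schomerus, K. Życzkowski, *Secular determinants of random unitary matrices*, J. Phys. A 29 (1996), 3641.
18. J.-M. Azaïs, M. Wschebor, *Level Sets and Extrema of Random Processes and Fields*, Wiley, 2009.
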